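\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\x}{\mathbf x}\newcommand{\y}{\mathbf y}\newcommand{\z}{\mathbf z}
\newcommand{\h}{\mathbf h}\newcommand{\bu}{\mathbf u}\newcommand{\bv}{\mathbf v}
\newcommand{\ba}{\mathbf a}\newcommand{\bb}{\mathbf b}
\newcommand{\bF}{\mathbf F}\newcommand{\bG}{\mathbf G}
\newcommand{\al}{{\boldsymbol\alpha}}\newcommand{\be}{{\boldsymbol\beta}}
\newcommand{\ga}{{\boldsymbol\gamma}}\newcommand{\la}{{\boldsymbol\lambda}}
\newcommand{\Ga}{{\boldsymbol\Gamma}}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}\newcommand{\cL}{\mathcal L}\newcommand{\cO}{\mathcal O}
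\newcommand{\cS}{\mathcal S}\newcommand{\cT}{\mathcal T}\newcommand{\cU}{\mathcal U}
\newcommand{\fM}{\mathfrak M}\newcommand{\fS}{\mathfrak S}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\codim}{codim}

\begin{document}
\title[Bihomogeneous forms in fewer variables]{Bihomogeneous forms: a nearly linear bound in the larger degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Hardy--Littlewood formula for $R$ forms of bidegree $(d_1,d_2)$ under a condition which is linear in $R$ and nearly linear in the larger degree. For $d_1\le d_2$ and boxes of equal size, it suffices that one singular locus has codimension at least a constant times $Rd_2(2^{d_1}+\log d_2)$. Schindler's theorem needs order $R^2d_22^{d_1+d_2}$. We difference in one set of variables only, and treat the other set by a determinant method.
\end{abstract}
\maketitle

\section{Introduction}

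For general systems of forms, the circle method gives an asymptotic formula for the number of integer zeros once the number of variables is exponentially large in the degree. This goes back to Birch \cite{Bir}, and the exponential comes from Weyl differencing. Schindler \cite{Sch} saved one differencing step for bihomogeneous forms. In this paper we show that the larger of the two degrees need not be differenced at all, and that it costs only a logarithm more than is necessary.

Let $\bF=(F_1,\dots,F_R)$ be integral forms of bidegree $(d_1,d_2)$, with $d_1,d_2\ge1$, in $\x=(x_1,\dots,x_{n_1})$ and $\y=(y_1,\dots,y_{n_2})$. Fix boxes $\cB_i\subset\R^{n_i}$ whose sides are parallel to the axes and have positive length at most $1$. For $P_1,P_2\ge2$, let $N(P_1,P_2)$ count the integer zeros of $\bF$ in $P_1\cB_1\times P_2\cB_2$. Let $V_1^*$ and $V_2^*$ be the subvarieties of $\mathbb A_{\mathbb C}^{n_1+n_2}$ on which the matrices $(\partial F_i/\partial x_j)$ and $(\partial F_i/\partial y_j)$, respectively, have rank less than $R$. Put
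\[
Q_1=P_1^{d_1},\qquad Q_2=P_2^{d_2},\qquad P=Q_1Q_2,\qquad
B=\frac{\log P}{\log\min\{P_1,P_2\}}.
\]
Thus $B=bd_1+d_2$ if $P_1=P_2^b$ with $b\ge1$. The expected formula is
\begin{equation}\label{HL}
N(P_1,P_2)=P_1^{n_1}P_2^{n_2}P^{-R}\bigl(\fS J+O(P^{-\eta})\bigr)
\end{equation}
for some $\eta>0$, where $\fS$ and $J$ are the singular series and integral, defined in \eqref{SJ}. Theorem 1.1 of \cite{Sch} establishes it when
\begin{equation}\label{old}
\codim V_i^*>2^{d_1+d_2-2}R\max\{(R+1)(d_1+d_2-1),\,B\}\qquad(i=1,2).
\end{equation}
In our main theorem either of $P_1,P_2$ may be the larger, so the assumption $d_1\le d_2$ only names the two sets of variables.

\begin{theorem}\label{main}
Suppose that $d_1\le d_2$ and
\[
\codim V_1^*\ge1000\,(2^{d_1}+\log_2d_2)\,RB.
\]
Then $\fS$ and $J$ converge absolutely and \eqref{HL} holds, with $\eta>0$ and the implied constant depending only on $\bF$ and the boxes. One has $\fS J>0$ if $\bF$ has a non-singular $p$-adic zero for every prime $p$ and a non-singular real zero in the interior of $\cB_1\times\cB_2$.
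\end{theorem}

The factor $RB$ is necessary. Indeed, if $P_1\ge P_2$ and $\mathbf 0\in\cB_2$, then the solutions with $\y=\mathbf 0$ rule out \eqref{HL} unless $n_2\ge RB$, and always $\codim V_1^*\le n_2$. So for fixed $d_1$ the theorem is best possible up to a factor $O(\log 2d_2)$, simultaneously in $R$, $d_2$ and the shape of the boxes. For $P_1=P_2$ and fixed $d_1$ we need order $Rd_2\log 2d_2$ variables. This is of interest even for $\sum x_i^{d_1}y_i^{d_2}=0$, where fixing $\x$ and using Vinogradov's mean value theorem needs order $d_2^2$ terms.

We have not optimised the constant $1000$. For small degrees the following by-product of the proof is better.

\begin{theorem}\label{second}
For any $d_1,d_2\ge1$ put $g=\max\{4,\,2d_2,\,d_12^{d_1}\}$. The conclusions of Theorem \ref{main} hold if
\[
\codim V_1^*\ge R+gR\max\Bigl\{\frac{3\log P}{\log Q_1},\ \frac{\log P}{\log Q_2}\Bigr\}.
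\]
\end{theorem}

For $P_1=P_2$ and $d_1=d_2=d\ge2$ this asks for $(6d2^d+1)R$, while the right side of \eqref{old} is $(2d-1)4^{d-1}R(R+1)$.

One would like to have \eqref{HL} whenever $\codim V_1^*\ge CRB$ with an absolute constant $C$. We do not prove this: we miss it by the factor $2^{d_1}+\log_2d_2$. We comment on these two terms in the last section.

Schindler \cite{Sch2} applied her theorem to Manin's conjecture, and Browning and Hu \cite{BH} reduced the number of variables for that problem in bidegree $(2,2)$. The closest work to ours is by Hochfilzer \cite{Hoc}, who made \eqref{old} linear in $R$ for the bidegrees $(1,1)$ and $(2,1)$, with better constants than ours. The recent estimates of Flores Galiote and Yeon \cite{FY} for weighted forms still cost a factor exponential in the total degree of a bihomogeneous component. Over $\mathbb F_q(t)$, Hase-Liu \cite{HL} has shown that quadratically many variables suffice for smooth hypersurfaces, using estimates for complete sums over finite fields.

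Our method is as follows. Differencing in $\x$ turns a large exponential sum into the statement that certain polynomials in $\y$ are close to integers. As in Rydin Myerson's repulsion argument \cite{RM}, we compare two frequencies at a time, and this gives the linear dependence on $R$. We count the solutions of the resulting inequalities by the determinant method of Bombieri and Pila \cite{BP} and Heath-Brown \cite{HB}, with congruences entering as in Coppersmith's work \cite{Cop}. For fixed frequencies this leads to Theorem \ref{second}, which is quadratic in $d_2$. To go further we let the frequencies depend on $\y$, and include their digits among the variables of the determinant. The digits that multiply terms of degree $d_2-t$ can be given weight proportional to $t$, so that their total cost is governed by $\sum_{t\le d_2}1/t$. Two further ideas are borrowed. Lemma \ref{det} adapts the pinning argument of Montanari \cite{Mon} and Raghavendra and Tan \cite{RT}, and Lemma \ref{tail} uses Clarkson's sampling argument \cite{Cla} in the form given by G\"artner and Welzl \cite{GW}.

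We write $e(t)=e^{2\pi it}$, $\|t\|$ for the distance from $t$ to $\Z$, and $|\cdot|$ for the maximum norm. The number $\eps>0$ is arbitrarily small and may change from line to line. Implied constants may depend on $\eps$, $\bF$ and the boxes. The hypothesis of either theorem bounds $B$ in terms of $\bF$, so we assume throughout that $B\ll1$ and that $P$ is large.

Section 2 contains the differencing. The determinant method occupies sections 3 and 4, and section 5 applies it to large values of exponential sums. Section 6 treats the minor arcs, and section 7 completes the proofs.

\section{Exponential sums}

For $\al\in\R^R$ put
\[
S(\al)=\sum_{\y\in P_2\cB_2}\sum_{\x\in P_1\cB_1}e(\al\cdot\bF(\x;\y)),\qquad
s_\y(\al)=P_1^{-n_1}\Bigl|\sum_{\x\in P_1\cB_1}e(\al\cdot\bF(\x;\y))\Bigr|.
\]
Let $D=\max\{d_1,2\}$ and $n=(D-1)n_1$, so that $g=\max\{2d_2,D2^{d_1}\}$. For $1\le l\le n_1$ we define a vector $\Ga_l(\h;\y)$ of $R$ integral forms of bidegree $(D-1,d_2)$, where $\h$ has $n$ coordinates. If $d_1\ge2$, write $\h=(\h^{(1)},\dots,\h^{(d_1-1)})$ and set
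\[
\Ga_l(\h;\y)=(\h^{(1)}\cdot\nabla_\x)\cdots(\h^{(d_1-1)}\cdot\nabla_\x)\,\partial\bF/\partial x_l .
\]
If $d_1=1$, set $\Ga_l(\h;\y)=h_l\,\partial\bF/\partial x_l$. Let $\cL\subset\mathbb A_{\mathbb C}^{n+n_2}$ be the variety on which the matrix with columns $\Ga_l$ has rank less than $R$, and let $r=\codim\cL$.

\begin{lemma}\label{codim}
One has $r\ge\codim V_1^*-R+1$.
\end{lemma}

\begin{proof}
If $d_1\ge2$, then $\cL$ is a cone which meets the subspace $\h^{(1)}=\dots=\h^{(d_1-1)}$ in a copy of $V_1^*$. Hence $r\ge\codim V_1^*$. Let $d_1=1$ and fix $\la\ne\mathbf0$. The equations $\la\cdot\partial\bF/\partial x_l=0$ define a cone in $\y$ of codimension at least $\codim V_1^*$, and omitting $j$ of them lowers the codimension by at most $j$. On stratifying by the set of $l$ with $h_l=0$, we see that the equations $\la\cdot\Ga_l=0$ also define a variety of codimension at least $\codim V_1^*$. Now let $\la$ vary over $\mathbb P^{R-1}$.
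\end{proof}

The next lemma is the comparison of two frequencies from \cite[section 3]{RM}, applied on two possibly different fibres.

\begin{lemma}\label{weyl}
Let $1\le H\le P_1$, and suppose that $s_\y(\al)\ge\delta$ and $s_{\y'}(\al')\ge\delta$. Then $\gg P^{-\eps}\delta^{2^{d_1}}H^n$ integer vectors $|\h|\le H$ satisfy
\[
\|\al\cdot\Ga_l(\h;\y)-\al'\cdot\Ga_l(\h;\y')\|\le H^{D-1}Q_1^{-1}\qquad(1\le l\le n_1).
\]
\end{lemma}

\begin{proof}
Multiply one sum by the conjugate of the other and fix the difference of the two summation variables. We obtain a sum $\sum_\x e(f(\x))$ of modulus $\gg\delta^2P_1^{n_1}$ over a sub-box of $P_1\cB_1$, where $f$ is a real polynomial of degree at most $d_1$ whose part of degree $d_1$ is $\al\cdot\bF(\x;\y)-\al'\cdot\bF(\x;\y')$.

Let $d_1\ge2$. Weyl differencing and Davenport's shrinking lemma \cite[Lemmas 2.1--2.4]{Bir}, which apply to any real polynomial, bound $|P_1^{-n_1}\sum_\x e(f(\x))|^{2^{d_1-1}}$ by $O(P^\eps H^{-n})$ times the number of $|\h|\le H$ with
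$\|(\h^{(1)}\cdot\nabla)\cdots(\h^{(d_1-1)}\cdot\nabla)\partial_lf\|\le H^{d_1-1}P_1^{-d_1}$ for all $l$. This is the claim.

If $d_1=1$ and $\theta_l=\partial_lf$, then $\delta^2\ll\prod_l(1+P_1\|\theta_l\|)^{-1}$. It remains to note that $\gg H(1+P_1\|\theta_l\|)^{-1}$ integers $|h_l|\le H$ satisfy $\|h_l\theta_l\|\le H/P_1$.
\end{proof}

We also need a weak pointwise bound. Let $\fM(\theta)$ be the set of $\al\in(\R/\Z)^R$ within $P^{\theta-1}$ of a point $\ba/q$ with $q\le P^\theta$.

\begin{lemma}\label{weak}
Suppose that the $F_i$ are linearly independent. For each small $\theta>0$ there is $\kappa>0$ such that $S(\al)\ll P_1^{n_1}P_2^{n_2}P^{-\kappa}$ for $\al\notin\fM(\theta)$.
\end{lemma}

\begin{proof}
Put $d=d_1+d_2$ and $X=P^{\theta/Rd}$. Let $\Theta$ be the vector of integral $d$-linear forms attached to $\bF$. By \cite[Lemma 4.1]{Sch}, either $S(\al)\ll P_1^{n_1}P_2^{n_2}X^{-2^{1-d}+\eps}$, or the following holds for one of the $d$ arguments of $\Theta$. For a proportion $\gg X^{-1/2}$ of the integer values $\mathbf w$, $|\mathbf w|<X$, of the other arguments, one has $\|\al\cdot\Theta(\mathbf w,\mathbf e_l)\|<X^{d-1}/P$ for all unit vectors $\mathbf e_l$.

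A non-zero form vanishes for a proportion $O(1/X)$ of the $\mathbf w$. So in the second case these vectors $\Theta(\mathbf w,\mathbf e_l)$ span $\R^R$. Cramer's rule, applied to $R$ independent ones, gives $1\le q\ll X^{R(d-1)}$ with $\|q\alpha_i\|\ll X^{R(d-1)}/P$ for all $i$. Hence $\al\in\fM(\theta)$.
\end{proof}

\section{A lemma on determinants}

Give the variables $v_1,\dots,v_\nu$ positive integer weights. The weight of a polynomial is its weighted degree. For a finite non-empty set $\Omega\subset\Z^\nu$, let $\mu_\Omega(s)$ be the dimension of the space of functions on $\Omega$ given by rational polynomials of weight at most $s$. Put $\Sigma_\Omega(\Delta)=\sum_{s<\Delta}\mu_\Omega(s)$. As $\mu_\Omega$ is non-decreasing, for every positive integer $\omega$ we have
\begin{equation}\label{sum}
\frac{\Sigma_\Omega(\Delta)}\omega-\mu_\Omega(\Delta)\le\sum_{t\ge1}\mu_\Omega(\Delta-t\omega)\le\frac{\Sigma_\Omega(\Delta)}\omega .
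\end{equation}
We show that a large set has a subset on which all evaluation determinants have a large common divisor.

\begin{lemma}\label{det}
Fix the weights, $A\ge1$, positive integers $\kappa_1,\kappa_2$ and a small $\eps>0$. Let $\Omega\subset\Z^\nu\cap[-P^A,P^A]^\nu$. For $j=1,2$ let $\zeta_j$ be an integral polynomial of weight at most $\kappa_j$ with $|\zeta_j|\le P^A$ on $\Omega$. Suppose that $\zeta_1$ takes $N_1$ values on $\Omega$, each at exactly $N_2$ points, and that $\zeta_2$ is injective on each fibre of $\zeta_1$.

If $P$ is large, there are a non-empty set $\Omega'\subset\Omega$, an integer $1\le\Delta\ll1$, and a positive integer $m$ with no prime factor below $\log P$, with the following properties. Writing $\mu=\mu_{\Omega'}(\Delta)$ and $\Sigma=\Sigma_{\Omega'}(\Delta)$, we have
\[
\mu\le\eps\Sigma,\qquad m\ge\bigl(N_1^{1/\kappa_1}N_2^{1/\kappa_2}P^{-O(A\eps)}\bigr)^{\Sigma}.
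\]
Moreover $m$ divides $\det(f_i(\bv_j))$ for all integral polynomials $f_1,\dots,f_\mu$ of weight at most $\Delta$ and all $\bv_1,\dots,\bv_\mu\in\Omega'$.
\end{lemma}

\begin{proof}
Since $\mu_{\Omega'}(s)\le(s+1)^\nu$, the function $\Sigma_{\Omega'}$ cannot grow by a factor $1+\eps$ at every step. So there is $\Delta_0=\Delta_0(\eps,\nu)$ such that every $\Omega'$ admits some $1\le\Delta\le\Delta_0$ with $\mu\le\eps\Sigma$. Put $M_0=(\Delta_0+1)^\nu$.

Call $c$ an \emph{exceptional} value of $\zeta_j$ on a set $\Omega''$ if some polynomial of weight at most $\Delta_0$ vanishes on $\Omega''\setminus\{\zeta_j=c\}$ but not on $\Omega''$. Functions with disjoint supports are independent, so there are at most $M_0$ exceptional values.

Let $T$ be a large fixed integer and $Y=P^{\eps/T}$. Let $T_j\ll1$ be the largest integer with $Y^{T_j}\le\max\{1,N_jP^{-\eps}\}$. Choose a point $\bv\in\Omega$ and primes $p_{ji}\in(Y,2Y]$, for $j=1,2$ and $i\le T_j$, independently and uniformly at random. A given non-zero integer of size $P^{O(1)}$ is divisible by $p_{ji}$ with probability $O(Y^{-1}\log P)$. For $0\le t_j\le T_j$ put
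\[
\Omega(t_1,t_2)=\{\bv'\in\Omega:\ \zeta_j(\bv')\equiv\zeta_j(\bv)\bmod p_{ji}\ \text{ for } j=1,2,\ i\le t_j\}.
\]

We first show that, if $T_j\ge1$, then $\zeta_j(\bv)$ is exceptional on $\Omega(t_1,t_2)$ with probability $o(1)$. For $j=2$, fix the primes and $\zeta_1(\bv)$. There are then $O(Y^{t_2})$ possibilities for $\Omega(t_1,t_2)$, so only $O(Y^{t_2})=o(N_2)$ of the $N_2$ choices of $\bv$ are exceptional. For $j=1$, call $\Omega(t_1,t_2)\cap\{\zeta_1=\zeta_1(\bv)\}$ the cell of $\bv$. Its expected size is $\ll1+N_2(Y^{-1}\log P)^{t_2}$. So with probability $1-o(1)$ it has at most $P^{\eps/2}N_2Y^{-t_2}$ points. For fixed primes, $O(Y^{t_1+t_2})$ cells belong to exceptional values. The small ones among them contain $O(P^{\eps/2}N_2Y^{t_1})=o(N_1N_2)$ points in all, which proves the claim.

Next consider the pairs $t_j=\max\{0,T_j-i\}$ for $0\le i\le T$. The expectation of $\mu_{\Omega(t_1,t_2)}(\Delta_0)$ is non-decreasing in $i$ and at most $M_0$. Fix $i<T$ such that it increases by at most $M_0/T$ from $i$ to $i+1$, and let $\Omega'=\Omega(t_1,t_2)$ for this $i$. Let $p$ be one of the $t_1+t_2$ primes that define $\Omega'$, attached to $\zeta_j$ say. Let $\Omega''\supset\Omega'$ be obtained by omitting the congruence modulo $p$, and put $c=\zeta_j(\bv)$. The primes attached to $\zeta_j$ are exchangeable. Hence, outside an event of probability at most $M_0/T$, we have $\mu_{\Omega''}(\Delta_0)=\mu_{\Omega'}(\Delta_0)$, and therefore
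\begin{equation}\label{same}
\mu_{\Omega''}(s)=\mu_{\Omega'}(s)\qquad(s\le\Delta_0).
\end{equation}
Suppose that $c$ is not exceptional on $\Omega''$. For each $0\le s\le\Delta_0$ choose $\mu_{\Omega''}(s)$ monomials of weight at most $s$, and as many points of $\Omega''\setminus\{\zeta_j=c\}$, with non-zero evaluation determinant. Multiply all these determinants and the values of $\zeta_j-c$ at all these points. The result is a non-zero integer of size $P^{O(1)}$ which depends only on $\Omega''$ and $c$, and so is independent of $p$.

Call $p$ \emph{useful} if it is not repeated, \eqref{same} holds, $c$ is not exceptional, and $p$ does not divide this integer. Each prime fails to be useful with probability at most $M_0/T+o(1)$. Also $(t_1+t_2)\log2Y\ll A\log P$. So if $T$ is large enough, there is an outcome in which the other primes have product at most $P^\eps$. Fix this outcome and choose $\Delta$ for $\Omega'$. The product $m_j$ of the useful primes attached to $\zeta_j$ satisfies $m_j\ge Y^{t_j}P^{-\eps}\ge N_jP^{-3\eps}$.

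Let $p$ be useful. By \eqref{same}, the functions on $\Omega''$ given by polynomials over $\Z_p$ of weight at most $\Delta$ form a free module of rank $\mu$. Consider the map from this module to $\Z_p^\mu$ given by evaluation at $\bv_1,\dots,\bv_\mu$. For $t\ge1$, multiply the monomials chosen for $s=\Delta-t\kappa_j$ by $(\zeta_j-c)^t$. This gives $\mu_{\Omega'}(\Delta-t\kappa_j)$ elements of the module which are independent modulo $p$, and whose values on $\Omega'$ are divisible by $p^t$. So at least that many elementary divisors of the map are divisible by $p^t$. Hence $\det(f_i(\bv_j))$ is divisible by $p^{\Sigma_j}$, where $\Sigma_j=\sum_{t\ge1}\mu_{\Omega'}(\Delta-t\kappa_j)$. By \eqref{sum} we have $\Sigma_j\ge(1/\kappa_j-\eps)\Sigma$, and we take $m=m_1^{\Sigma_1}m_2^{\Sigma_2}$.
\end{proof}

\section{A bound for small fractional parts}

We now write $\z$ for the second argument of $\Ga_l$. Give the coordinates of $\h$ weight $2d_2$ and those of $\z$ weight $2D$. Then $\Ga_l(\h;\z)$ is homogeneous of weight $E=2d_2(2D-1)$.

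Choose $\dim\cL$ general integral linear combinations $\ell_j$ of the $h_i^D$ and $z_i^{d_2}$. They have no common zero on $\cL$ except the origin. By the Nullstellensatz there are positive integers $c_0$ and $E_0$ with the following property: $c_0$ times any monomial of weight at least $E_0$ lies in the ideal of $\Z[\h,\z]$ generated by the $\ell_j$ and the $R\times R$ minors of $(\Ga_l)_l$. Call a prime $p$ \emph{good} if $p\nmid c_0$. If $\ba\in\Z^R$ is not divisible by $p$, then over $\Z_p$ the minors lie in the ideal generated by the $\ba\cdot\Ga_l$. So for good $p$,
\begin{equation}\label{null}
\text{all monomials of weight at least $E_0$ lie in }(\ell_j,\ \ba\cdot\Ga_l)_{j,l}\subset\Z_p[\h,\z].
\end{equation}

The next lemma is the main tool of the paper. It is uniform in the coefficients of the polynomials $\psi$.

\begin{lemma}\label{tool}
Fix distinct good primes $p_1,\dots,p_k$ and finitely many positive integers $\tau_j$ (possibly none). Let $W>1$, $H=W^{1/D}$, $Z\ge W^{k/d_2}$ and $X_j\ge1$. Let $q_i\ge W^2$ be a power of $p_i$, and let $\ba_i\in\Z^R$ be not divisible by $p_i$. Assume that $Z$, the $X_j$ and the $q_i$ are at most $P^{O(1)}$. For $i\le k$ and $l\le n_1$ let
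\[
\psi_{il}(\h,\z,\bu)=\psi_{il0}(\h,\z)+\sum_ju_j\psi_{ilj}(\h,\z)
\]
be a real polynomial of degree at most $D-1$ in $\h$, with $\deg_\z\psi_{il0}\le d_2-1$ and $\deg_\z\psi_{ilj}\le d_2-\tau_j$.

Let $\sigma,\rho>0$. Suppose that for at least $\sigma Z^{n_2}$ integer vectors $|\z|\le Z$ there are integers $|u_j|\le X_j$ such that, for each $i$, at least $\rho H^n$ integer vectors $|\h|\le H$ satisfy
\begin{equation}\label{ineq}
\bigl\|\ba_i\cdot\Ga_l(\h;\z)/q_i+\psi_{il}(\h,\z,\bu)\bigr\|\ll1/q_i\qquad(1\le l\le n_1).
\end{equation}
Then
\[
\sigma^{d_2}\rho^{Dk}\ll P^\eps W^{-kr}\prod_jX_j^{2d_2/\tau_j}.
\]
\end{lemma}

\begin{proof}
Reduce $\ba_i$ modulo $q_i$ and the coefficients of $\psi_{il}$ modulo $1$. For each of the given $\z$ fix one $\bu$, and for each $i$ fix exactly $\lceil\rho H^n\rceil$ solutions $\h_i$ of \eqref{ineq}. For each such solution there are integers $\Phi_{il}$ with
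\begin{equation}\label{Phi}
\ba_i\cdot\Ga_l(\h_i;\z)+\Phi_{il}\equiv0\bmod q_i,\qquad
\Phi_{il}-q_i\psi_{il}(\h_i,\z,\bu)\ll1 .
\end{equation}
Let $\Omega$ be the set of all resulting points $(\z,\bu,\h_1,\dots,\h_k,(\Phi_{il}))$. Their coordinates have size $P^{O(1)}$. Give $u_j$ weight $D\tau_j$ and $\Phi_{il}$ weight $E-1$. Then $\psi_{il}$ has weight at most $E-2$.

Let $\zeta_1$ be an integral linear form in $\z$, and $\zeta_2$ one in $(\h_1,\dots,\h_k)$, with coefficients of size $P^{O(1)}$, each injective on the integer points of the relevant box. Lemma \ref{det} gives $\Omega',\Delta,\mu,\Sigma$ and $m$, with
\begin{equation}\label{gain}
m\ge\bigl((\sigma Z^{n_2})^{1/2D}(\rho H^n)^{k/2d_2}P^{-O(\eps)}\bigr)^\Sigma .
\end{equation}

Filter the ring of functions on $\Omega'$ by weight, and let $\cG=\bigoplus\cG_s$ be the associated graded algebra. We use two simple facts. First, take any graded algebra over a field with the same Hilbert function as $\cG$, homogeneous generators of positive weight, and a monomial order. Call a monomial \emph{standard} if it is not a linear combination of smaller monomials of the same weight. The standard monomials form a basis which is closed under division. By \eqref{sum}, the exponents of a generator of weight $\omega$, summed over the standard monomials of weight at most $\Delta$, therefore total at most $\Sigma/\omega$.

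Second, let $\cD$ be the evaluation determinant of the standard monomials of $\cG$ of weight at most $\Delta$, in the coordinates of $\Omega$. We evaluate at $\mu$ points of $\Omega'$, chosen so that $\cD\ne0$. Take any other $\mu$ polynomials, over an extension of $\Q$, whose classes form bases of $\cG_0,\dots,\cG_\Delta$. By block triangularity, their determinant at the same points is $\pm\cD$ times the determinants of the changes of basis in these spaces. In particular it is not affected by terms of lower weight.

Let $A_0$ be the total weight contributed by $\z$ to the monomials in $\cD$, and $A_i$ that contributed by $\h_i$. Then $A_0\le n_2\Sigma$. Put $U=W^{1/2Dd_2}=H^{1/2d_2}$. Replacing each $\Phi_{il}$ by $\Phi_{il}-q_i\psi_{il}$ does not change $\cD$, so \eqref{Phi} gives
\begin{equation}\label{arch}
|\cD|\ll Z^{A_0/2D}\,U^{A_1+\dots+A_k}\prod_jX_j^{\Sigma/D\tau_j}.
\end{equation}

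Now fix $i$, write $p=p_i$, and let $U_i\asymp U$ be the largest power of $p$ not exceeding $U$. Since $U^E\le W^2$, we have $U_i^E\mid q_i$. Put $\z'=U_i^{-2D}\z$ and $\h'=U_i^{-2d_2}\h_i$. Let $\cO$ be the $\Z_p$-subalgebra of $\cG\otimes\Q_p$ generated by $\z'$, $\h'$ and the remaining coordinates. Its graded pieces are lattices, so $\cO/p\cO$ has the same Hilbert function as $\cG$.

Adjoin the redundant generators $\ell_j(\h',\z')$ and $\ba_i\cdot\Ga_l(\h';\z')$. Use a monomial order which first compares the weight contributed by the generators $\h',\z'$. By \eqref{null}, that weight is less than $E_0$ in every standard monomial of $\cO/p\cO$. These standard monomials form a $\Z_p$-basis of $\cO$. We represent the generator $\ba_i\cdot\Ga_l(\h';\z')$ by the polynomial
\[
U_i^{-E}\bigl(\ba_i\cdot\Ga_l(\h_i;\z)+\Phi_{il}\bigr).
\]
It has the same class in $\cG_E$, and it is $p$-integral on $\Omega$ by \eqref{Phi}. Each $\ell_j(\h',\z')$ has weight $2Dd_2$ and $p$-adic size at most $U_i^{2Dd_2}$ on $\Omega$. By the first fact, the determinant $\cD'$ of this basis up to weight $\Delta$ satisfies $|\cD'|_p\le U_i^{E_0\mu+\Sigma\dim\cL}$.

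The monomials in $\cD$, written in terms of $\z'$ and $\h'$ in place of $\z$ and $\h_i$, lie in $\cO$. By the second fact $U_i^{-A_0-A_i}\cD\in\cD'\Z_p$, and so
\begin{equation}\label{padic}
|\cD|_{p_i}\ll U^{E_0\mu+\Sigma\dim\cL-A_0-A_i}.
\end{equation}

The non-zero integer $\cD$ is divisible by $m$, which is coprime to the $p_i$. Hence $m\le|\cD|\prod_i|\cD|_{p_i}$. Insert \eqref{arch} and \eqref{padic}, and use $Z^{1/2D}\ge U^k$, $A_0\le n_2\Sigma$, $\mu\le\eps\Sigma$ and $\dim\cL=n+n_2-r$. This gives
\[
m^{1/\Sigma}\ll P^{O(\eps)}Z^{n_2/2D}\,U^{k(n-r)}\prod_jX_j^{1/D\tau_j}.
\]
Compare this with \eqref{gain} and raise to the power $2Dd_2$.
\end{proof}

\section{Large values on the fibres}

Fix a good prime $p$, and let $Q$ be the power of $p$ with $P\le Q<pP$. Let $\cT$ be any coset of $(Q^{-1}\Z/\Z)^R$ in $(\R/\Z)^R$, and let $P^{-2R}\le\delta\le1$. All estimates will be uniform in $\cT$ and $\delta$. We regard $\y$ and $\y'$ as independent uniformly random integer points of $P_2\cB_2$, and put
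\[
\cA_\y=\{\al\in\cT:s_\y(\al)\ge\delta\},\qquad\pi(\al)=\mathbb P(\al\in\cA_\y).
\]
We also write
\[
\Lambda=2^{d_1}+\log_2(2d_2),\qquad W_0=\min\{Q_1^{1/3},Q_2\}.
\]

Let $\tau$ run over the powers $1,2,4,\dots$ not exceeding $d_2$, and put $\tau'=\min\{2\tau-1,d_2\}$. For an integer $1\le m\le P_2$ and an integer vector $\y_0\ll P_2$, expand
\begin{equation}\label{expand}
\Ga_l(\h;\y_0+m\z)=m^{d_2}\Ga_l(\h;\z)+\sum_\tau m^{d_2-\tau'}\bG_{l\tau}(\h,\z),
\end{equation}
where $\bG_{l\tau}$ collects the terms whose degree in $\z$ lies between $d_2-\tau'$ and $d_2-\tau$. Its coefficients are integers of size $O(P_2^{\tau'})$ which depend on $\y_0$ and $m$.

We shall use at most $2R$ auxiliary variables $u_j$ for each $\tau$, with $\tau_j=\tau$ and $X_j=X_\tau=Q_1^2P_2^{2\tau}$. Since $d_2\le B$, $D\le2d_1$ and $P\le P_1^B$, their cost in Lemma \ref{tool} is controlled by
\begin{equation}\label{cost}
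Q_1^{Rd_2}\,\delta^{-D2^{d_1}}\prod_\tau X_\tau^{4Rd_2/\tau}
\le Q_1^{17Rd_2+4RB2^{d_1}}Q_2^{8R\log_2(2d_2)}\le Q_1^{25RB\Lambda}.
\end{equation}

For $1<W\le W_0$, say that $\al,\al'\in\cT$ are \emph{$W$-separated} if the order of $\al-\al'$ lies in $[W^2,P/W^2]$. The differences of order at most $P/W^2$ form a subgroup of index $O(W^{2R})$. Hence
\begin{equation}\label{classes}
\begin{gathered}
\text{$\cT$ splits into $O(W^{2R})$ classes, in which each element is}\\
\text{$W$-separated from all but at most $W^{2R}$ elements of its class.}
\end{gathered}
\end{equation}

\begin{lemma}\label{pair}
Let $1<W\le W_0$.

i) If $\al$ and $\al'$ are $W$-separated, then $(\pi(\al)\pi(\al'))^{d_2}\delta^{D2^{d_1}}\ll P^\eps W^{-r}$.

ii) The probability $\sigma$ that $\cA_\y\times\cA_{\y'}$ contains a $W$-separated pair satisfies
\[
\sigma^{d_2}\ll P^\eps W^{-r}Q_1^{25RB\Lambda}.
\]
\end{lemma}

\begin{proof}
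Put $H=W^{1/D}$ and $Z=W^{1/d_2}$. Let $\al,\al'$ be $W$-separated, and let $q'$ be the order of their difference. Let $m$ be the largest power of $p$ with $m^{d_2}\le\min\{q'/W^2,Q_2/W\}$. Then $mZ\le P_2$ and
\[
m^{d_2}(\al-\al')\equiv\ba/q\bmod1,\qquad p\nmid\ba,\qquad W^2\le q\ll Q_1/W,
\]
where $q$ is a power of $p$. The error $H^{D-1}/Q_1$ in Lemma \ref{weyl} is thus $O(1/q)$.

Consider any set of pairs $(\y,\y')$ of probability $\sigma'$. By averaging, there are $\y_0,\y_0'\ll P_2$ such that it contains $(\y_0+m\z,\y_0'+m\z)$ for $\gg\sigma'Z^{n_2}$ vectors $|\z|\le Z$. If $\al\in\cA_{\y_0+m\z}$ and $\al'\in\cA_{\y_0'+m\z}$, then Lemma \ref{weyl} and \eqref{expand} give $\gg P^{-\eps}\delta^{2^{d_1}}H^n$ solutions $|\h|\le H$ of
\begin{equation}\label{two}
\Bigl\|\frac{\ba\cdot\Ga_l(\h;\z)}q+\sum_\tau m^{d_2-\tau'}(\al\cdot\bG_{l\tau}-\al'\cdot\bG'_{l\tau})\Bigr\|\ll\frac1q\qquad(1\le l\le n_1).
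\end{equation}
Here $\bG'_{l\tau}$ belongs to $\y_0'$. For part i) take $\sigma'=\pi(\al)\pi(\al')$, and apply Lemma \ref{tool} with $k=1$ and no auxiliary variables.

In part ii) the frequencies depend on $(\y,\y')$. There are $O(P^\eps Q_1^R)$ possibilities for $m$ and $\ba/q$, so we may fix them and take $\sigma'\gg\sigma P^{-\eps}Q_1^{-R}$. Approximate $m^{d_2-\tau'}\al$ and $m^{d_2-\tau'}\al'$ modulo $1$, to within $1/X_\tau$, by vectors $\bu_\tau/X_\tau$ and $\bu_\tau'/X_\tau$ with integers of size at most $X_\tau$ as numerators. This changes the left side of \eqref{two} by
\[
\ll\sum_\tau H^{D-1}Z^{d_2}P_2^{\tau'}X_\tau^{-1}\ll W^2Q_1^{-2}\ll1/q .
\]
Now apply Lemma \ref{tool} with $k=1$ and these auxiliary variables, and use \eqref{cost}.
\end{proof}

If $\delta\pi(\al)\ge w$ and $\delta\pi(\al')\ge w$, then the left side in part i) is at least $w^g$. Taking $W=P^\eps w^{-g/r}$ and using \eqref{classes}, we deduce that
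\begin{equation}\label{popular}
\#\{\al\in\cT:\delta\pi(\al)\ge w\}\ll P^\eps w^{-4gR/r}\qquad\text{if }0<w\le1\text{ and }P^\eps w^{-g/r}\le W_0 .
\end{equation}

We next show that $\cA_\y$ is rarely large. For the rest of this section assume that $Q_1\le Q_2$, and put
\begin{equation}\label{LKW}
L=\Bigl\lceil\frac{2\log Q_2}{\log Q_1}\Bigr\rceil,\qquad K=Q_1^{3R\log_2(2L)},\qquad W=Q_1^{1/13}.
\end{equation}
Thus $2\le L\le3\log Q_2/\log Q_1\le3B/d_1$.

\begin{lemma}\label{tail}
There is $C\ll1$ such that, for each integer $k\ge1$, the probability $\sigma_k$ that $\#\cA_\y>CK^k$ satisfies
\[
\sigma_k^{d_2}\ll P^\eps\bigl(W^{-r}Q_1^{25RB\Lambda}\bigr)^k .
\]
For $k\ge L$ it is zero.
\end{lemma}

\begin{proof}
Fix distinct good primes $p_1,\dots,p_L$. Let $m_j$ be the largest power of $p_j^2$ not exceeding $P_2^{1/L}$, and put $M_j=m_j^{d_2}$ and $M=\prod M_j$. Then $Q_1^{1/3}\ll M_j\le Q_1^{1/2}$ and $M\asymp Q_2$. Represent $\al$ in $[0,1)^R$ and define, coordinatewise,
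\[
\bb(\al)=\lfloor M\al\rfloor,\qquad\ga(\al)=\lfloor Q_1(M\al-\bb(\al))\rfloor .
\]
Then $\ga$ takes $O(Q_1^R)$ values, and
\begin{equation}\label{round}
\ga(\al)=\ga(\al')\quad\Longrightarrow\quad\al-\al'=(\bb(\al)-\bb(\al'))/M+O(1/P).
\end{equation}
Construct a second modulus $\widetilde M$ in the same way from $L$ other good primes.

Call $(\ga(\al),\ \bb(\al)\bmod\sqrt M)$ the \emph{label} of $\al$ for $M$. Suppose that $\al$ and $\al'$ have the same labels for both moduli. Then $\al-\al'$ is within $O(1/P)$ of a point of $M^{-1/2}\Z^R$ and of a point of $\widetilde M^{-1/2}\Z^R$. Since $(M\widetilde M)^{1/2}=o(P)$, these points coincide. Since the moduli are coprime, the point is integral. So only $O(1)$ elements of $\cT$ share a given pair of labels.

For $\cS\subset\{1,\dots,L\}$, call $j\in\cS$ \emph{free in $\cS$} if there are $\al,\al'\in\cA_\y$ with $\ga(\al)=\ga(\al')$ and
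\[
\bb(\al)\equiv\bb(\al')\bmod M_i\quad(i\in\cS\setminus\{j\}),\qquad
\bb(\al)\not\equiv\bb(\al')\bmod\sqrt{M_j}.
\]
Suppose that no $\cS$ has more than $k$ free indices. Let $\cU$ be a set of at least $2k$ indices. A random element of a random $2k$-subset of $\cU$ is free in it with probability at most $1/2$. So there is $\cS'\subset\cU$ with $2k-1$ elements such that at most half of the $j\in\cU\setminus\cS'$ are free in $\cS'\cup\{j\}$. For all other $j\in\cU$, the residue $\bb\bmod\sqrt{M_j}$ is determined on $\cA_\y$ by $\ga$ and the residues $\bb\bmod M_i$ with $i\in\cS'$.

Start with $\cU=\{1,\dots,L\}$, replace $\cU$ by the set of those free $j$, and repeat until fewer than $2k$ indices remain. We find that the label is determined on $\cA_\y$ by $\ga$ and at most $2k\log_2(2L)$ of the residues $\bb\bmod M_i$. Thus $\cA_\y$ has $O(Q_1^{R+Rk\log_2(2L)})=O(K^{k/2})$ labels for $M$. If the same holds for $\widetilde M$, then $\#\cA_\y\ll K^k$.

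Consequently, if $C$ is large and $\#\cA_\y>CK^k$, then for one of the two moduli some $\cS$ has more than $k$ free indices. In particular $k<L$. At the cost of a constant factor in $\sigma_k$ we fix the modulus, say $M$, the set $\cS$, and $k$ free indices, say $1,\dots,k$. Put $m=\prod_{j\notin\cS}m_j$. For $i\le k$, take the pair $\al,\al'$ that makes $i$ free, and put $\be_i=(\bb(\al)-\bb(\al'))/M$. Then $M_im^{d_2}\be_i\in\Z^R$, and
\[
m^{d_2}\be_i\equiv\ba_i/q_i\bmod1,\qquad p_i\nmid\ba_i,\qquad q_i\mid M_i,\qquad q_i>\sqrt{M_i}\ge W^2 .
\]
We fix all the $\ba_i/q_i$ at the cost of a factor $Q_1^{Rk}$.

Let $H=W^{1/D}$. We have $\Ga_l(\h;\y)\ll H^{D-1}Q_2$ for $|\h|\le H$. So Lemma \ref{weyl} with $\y'=\y$, together with \eqref{round}, gives for each $i$ at least a constant times $P^{-\eps}\delta^{2^{d_1}}H^n$ solutions of
\[
\|\be_i\cdot\Ga_l(\h;\y)\|\ll W/Q_1\le1/q_i\qquad(1\le l\le n_1).
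\]
Write $\y=\y_0+m\z$, where $\y_0$ has coordinates in $[0,m)$ and $|\z|\le Z$. Here we may take $Z\asymp P_2/m$ with $Z\ge\prod_{j\in\cS}m_j\ge W^{k/d_2}$. For some $\y_0$, the $\y$ under consideration give $\gg\sigma_kQ_1^{-Rk}Z^{n_2}$ vectors $\z$. In \eqref{expand} we have
\[
m^{d_2-\tau'}\be_i\equiv\bu_{i\tau}/(M_im^{\tau'})\bmod1
\]
with integer vectors $|\bu_{i\tau}|\le M_im^{\tau'}\le X_\tau$. Lemma \ref{tool} applies with these auxiliary variables, and \eqref{cost} completes the proof.
\end{proof}

\section{Circle method}

From now on we assume the hypothesis of Theorem \ref{main} or of Theorem \ref{second}. In particular the $F_i$ are linearly independent. The letter $c$ denotes a small positive constant depending only on $\bF$. Let $S^*(\al)$ be the mean of $s_\y(\al)$ over $\y$, so that $S(\al)\ll P_1^{n_1}P_2^{n_2}S^*(\al)$.

\begin{lemma}\label{mean}
For $0<t\le1$ one has
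\[
\int_{[0,1]^R}\min\{S^*(\al),t\}\,d\al\ll P^{-R+\eps}(t^c+P^{-c}).
\]
\end{lemma}

\begin{proof}
We have $S^*(\al)\ll P^{-2R}+\sum_\delta\delta\,\mathbb P(s_\y(\al)\ge\delta)$, where $\delta$ runs over the $O(\log P)$ powers of $2$ in $[P^{-2R},1]$. The integral is $Q^{-R}$ times an average of sums over the cosets $\cT$. So it suffices to prove that
\begin{equation}\label{goal}
\sum_{\al\in\cT}\min\{\delta\pi(\al),t\}\ll P^\eps(t^c+P^{-c}).
\end{equation}
Suppose that $r\ge4gR+1$ and that $\Xi\ge1$ satisfies $\Xi^{g/r}\le W_0P^{-c}$. By \eqref{popular}, the $\al$ with $\delta\pi(\al)\asymp w\ge1/\Xi$ contribute $\ll P^\eps\min\{w,t\}w^{-1+1/r}\le P^\eps t^{1/r}$. After a dyadic summation, only the $\al$ with $\delta\pi(\al)<1/\Xi$ remain.

Under the hypothesis of Theorem \ref{second}, Lemma \ref{codim} gives $r\ge1+gR\log P/\log W_0$. Since $W_0^4\le P$, we have $r\ge4gR+1$, and we may take $\Xi=P^{R+c}$. The remaining $\al$ contribute $O(P^{-c})$, because $\#\cT\ll P^R$.

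Now assume the hypothesis of Theorem \ref{main}. It gives $\codim V_1^*\ge666RB\Lambda$, and so $r\ge650RB\Lambda$. If $Q_1\ge Q_2$, the hypothesis of Theorem \ref{second} holds, because $g\le2d_22^{d_1}$ and the maximum there is at most $3B/d_2$. So let $Q_1<Q_2$ and use the notation \eqref{LKW}. Since $L\le3B/d_1$ and $d_2\le B$, we have
\[
d_2\log_2(2L)\le d_2\log_2(2d_2)+d_2\log_2(3B/d_2)\le B\Lambda,\qquad D\log_2(2L)\le DL\le6B .
\]
Hence $g\log_2(2L)\le6B\Lambda$. It follows that $r\ge4gR+1$ and $K^{4g/r}\le Q_1^{1/9}$, so we may take $\Xi=K^4$. It also follows that
\begin{equation}\label{save}
W^{-r}Q_1^{25RB\Lambda}\le Q_1^{-25RB\Lambda}\le K^{-8d_2}.
\end{equation}

Let $\pi'(\al)$ be the probability that $\al\in\cA_\y$ and $\#\cA_\y\le CK$. Lemma \ref{tail} and \eqref{save} give
\[
\sum_{\al}(\pi(\al)-\pi'(\al))\ll P^\eps\sum_{1\le k<L}K^{k+1-8k}\ll K^{-1}.
\]
Clearly $\sum\pi'(\al)\le CK$. This proves \eqref{goal} when $\delta\le K^{-2}$.

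If $\delta>K^{-2}$, the remaining $\al$ have $\pi(\al)\le K^{-2}$. Let $\Pi$ be the sum of $\pi'(\al)$ over them. By Lemma \ref{pair} ii) and \eqref{save}, the sum of $\pi'(\al)\pi'(\al')$ over all $W$-separated pairs is $O(K^2\cdot P^\eps K^{-8})$. Cauchy's inequality over the classes in \eqref{classes} now yields
\[
\Pi^2\ll W^{2R}\bigl(W^{2R}K^{-2}\Pi+P^\eps K^{-6}\bigr).
\]
As $W^{4R}\le K$, we obtain $\Pi\ll K^{-1}$. This proves \eqref{goal}.
\end{proof}

Taking $t=P^{-\kappa}$ with $\kappa$ from Lemma \ref{weak}, we obtain the minor arc estimate.

\begin{lemma}\label{minor}
For each small $\theta>0$ there is $\eta>0$ such that
\[
\int_{\al\notin\fM(\theta)}|S(\al)|\,d\al\ll P_1^{n_1}P_2^{n_2}P^{-R-\eta}.
\]
\end{lemma}

\section{Conclusions}

Put
\[
S_{\ba,q}=q^{-n_1-n_2}\sum_{\x,\y\bmod q}e(\ba\cdot\bF(\x;\y)/q),\qquad
I(\ga)=\int_{\cB_1\times\cB_2}e(\ga\cdot\bF(\x;\y))\,d\x\,d\y .
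\]
With $\ba$ running over the residues modulo $q$ for which $\gcd(q,a_1,\dots,a_R)=1$, define
\begin{equation}\label{SJ}
\fS=\sum_{q=1}^\infty\sum_\ba S_{\ba,q},\qquad J=\int_{\R^R}I(\ga)\,d\ga .
\end{equation}

\begin{proof}[Proof of Theorems \ref{main} and \ref{second}]
Fix a small $\theta>0$ with $(2R+4)\theta\le1/B$. The arcs of $\fM(\theta)$ are then disjoint, with total measure $O(P^{-R+(2R+1)\theta})$. For $q\le P^\theta$ and $|\ga|\le P^\theta$, splitting into residue classes gives
\begin{equation}\label{major}
S(\ba/q+\ga/P)=P_1^{n_1}P_2^{n_2}\bigl(S_{\ba,q}I(\ga)+O(P^{2\theta-1/B})\bigr).
\end{equation}
This is \cite[Lemma 5.3]{Sch}, whose proof uses no hypothesis on the singular loci. The error term contributes $O(P_1^{n_1}P_2^{n_2}P^{-R-\theta})$ to the integral over $\fM(\theta)$. By orthogonality and Lemma \ref{minor}, therefore,
\begin{equation}\label{trunc}
N(P_1,P_2)=P_1^{n_1}P_2^{n_2}P^{-R}\Bigl(\sum_{q\le P^\theta}\sum_\ba S_{\ba,q}\int_{|\ga|\le P^\theta}I(\ga)\,d\ga+O(P^{-\eta})\Bigr).
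\end{equation}

To complete the series and the integral, integrate the absolute value of \eqref{major} over $\fM(\theta)\setminus\fM(\theta/2)$ and apply Lemma \ref{minor} with $\theta/2$. With $X=P^\theta$ we find that
\[
\sum_{q,\ba}\ \int_{X^{1/2}<\max\{q,|\ga|\}\le X}|S_{\ba,q}I(\ga)|\,d\ga\ll X^{-c}.
\]
The hypotheses involve $P_1$ and $P_2$ only through $\log P_1/\log P_2$, so this holds for all large $X$. Summing over $X^2,X^4,X^8,\dots$ shows that the range $\max\{q,|\ga|\}>X$ contributes $O(X^{-c})$. Now $S_{\mathbf0,1}=1$, and $I$ is continuous with $I(\mathbf0)>0$. Hence $\fS$ and $J$ converge absolutely, and \eqref{trunc} gives \eqref{HL}.

Being absolutely convergent, $\fS$ is the convergent product of the $p$-adic densities. By Hensel's lemma each of these is positive when there is a non-singular $p$-adic zero. Since $I$ is integrable, the image under $\bF$ of Lebesgue measure on $\cB_1\times\cB_2$ has a continuous density, whose value at $\mathbf0$ is $J$. Given a non-singular zero in the interior of the box, the implicit function theorem bounds this density below near $\mathbf0$. Thus $J>0$.
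\end{proof}

We end with the two terms that separate Theorem \ref{main} from the ideal statement. The term $2^{d_1}$ is tied to Birch's problem. Let $G$ be a non-singular form of degree $d$ in $s$ variables. Then $G(x_1y_1,\dots,x_sy_s)$ has bidegree $(d,d)$ and $\codim V_1^*\ge s/2$, as observed by Yamagishi \cite[Theorem 5.1]{Yam}. So a subexponential bound in $d_1$ would give the Hasse principle for non-singular forms in subexponentially many variables. For comparison, Diao and Wurzinger \cite{DW} have recently reached $s\ge2^{d+1}-3$. The term $\log_2d_2$ arises in \eqref{cost} and in the halving argument of Lemma \ref{tail}. We see no reason for it to be necessary, but we have not been able to remove it.

\end{document}
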